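\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Haus}{\dim_{\mathrm{H}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sat}{sat}
\DeclareMathOperator{\spn}{span}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title{Furstenberg's sumset problem for non-homogeneous systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Furstenberg's sumset conjecture, a theorem of Hochman and Shmerkin, to arbitrary ergodic measures on non-homogeneous self-similar and self-conformal sets. No Gibbs, separation or Diophantine condition is assumed. For example, given finitely many self-similar systems on the line, all convolutions of dilates of their ergodic measures have the expected dimension if and only if no two of the systems contain homogeneous subsystems with the same ratio. We also characterize the planar self-similar systems for which no ergodic measure has an exceptional projection.
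\end{abstract}

\maketitle

\section{Introduction and motivation}

\subsection{Furstenberg's sumset problem}
Measures which come from unrelated dynamical systems should have a convolution that is as large as possible. We say that exact dimensional probability measures $\mu_1,\dots,\mu_k$ on $\R$ \emph{resonate} if there are non-zero numbers $a_1,\dots,a_k$ such that
\[
\dim(a_1\mu_1*\dots*a_k\mu_k)<\min\{1,\dim\mu_1+\dots+\dim\mu_k\}.
\]
Here $a\mu$ is the image of $\mu$ under $y\mapsto ay$, and $\dim$ is the lower Hausdorff dimension, see Section \ref{DIM}. The terminology goes back to \cite{PS}. The following result of \cite{HS} settled Furstenberg's sumset conjecture.

\begin{thm}[Hochman--Shmerkin]\label{HSthm}
Let $p,q\geq2$ be multiplicatively independent integers. An ergodic $\times p$ invariant measure and an ergodic $\times q$ invariant measure never resonate.
\end{thm}

This theorem covers all ergodic measures, but only maps with a single slope. To describe what is known for other maps, we use iterated function systems (IFS) $\Phi=\{\varphi_i\}_{i\in\mathcal A}$, with $\mathcal A$ finite. We call $\Phi$ \emph{self-similar} if it consists of contracting similarities of $\R^d$, and \emph{homogeneous} if they also share their linear part. We call $\Phi$ \emph{conformal} if it consists of $C^{1+\gamma}$ maps of a compact interval into itself, with $\gamma>0$ and $0<|\varphi_i'|<1$. Overlaps are allowed. We write $\Phi^+$ for the set of non-empty compositions of maps in $\Phi$. An \emph{ergodic measure of $\Phi$} is the image under the coding map of an ergodic shift invariant probability measure.

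For non-homogeneous systems, Theorem \ref{HSthm} was extended in \cite{HS} to Gibbs measures under strong separation. The separation condition was removed in \cite{BKPW}.

\begin{thm}[B\'ar\'any--K\"aenm\"aki--Py\"or\"al\"a--Wu]\label{BKPWthm}
Let $\Phi,\Psi$ be conformal, and let $\lambda(\varphi)$ be the value of $|\varphi'|$ at the fixed point of $\varphi$. Suppose that $0$ is an accumulation point of $\{\log\lambda(\varphi)-\log\lambda(\psi):\varphi\in\Phi^+,\psi\in\Psi^+\}$. Then quasi-Bernoulli measures of $\Phi$ and $\Psi$ do not resonate.
\end{thm}

See \cite{Py} for further results in which one of the measures is self-conformal. Arbitrary ergodic measures were treated by Jordan and Rapaport \cite{JR} and by Bruce and Jin \cite{BJ}, for homogeneous systems. It is pointed out in \cite{BKPW} that Theorem \ref{BKPWthm} does not easily extend to ergodic measures, and that the results of \cite{BJ} do not seem to extend to conformal systems. This leaves the following problem.

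\begin{prob}\label{PROB}
Extend Theorem \ref{HSthm} to all ergodic measures of non-homogeneous systems.
\end{prob}

We solve this problem. Our first result says that resonance forces an exact coincidence of derivatives.

\begin{thm}\label{CONF}
Let $\mu,\nu$ be ergodic measures of conformal systems $\Phi,\Psi$. If $\mu$ and $\nu$ resonate, then there are $\varphi\in\Phi^+$, $\psi\in\Psi^+$ and $r\in\R$ such that
\[
\mu(\{\varphi'=r\})>0\quad\text{and}\quad\nu(\{\psi'=r\})>0.
\]
\end{thm}

For self-similar systems we obtain a necessary and sufficient condition, for any number of summands.

\begin{defn}
For a self-similar system $\Phi$ on $\R$, let $R(\Phi)$ be the set of numbers $r$ such that two distinct maps in $\Phi^+$ have derivative $r$.
\end{defn}

Thus $R(\Phi)$ lists the ratios of the non-trivial homogeneous subsystems of $\Phi$.

\begin{thm}\label{SUM}
Let $\Phi_1,\dots,\Phi_k$ be self-similar systems on $\R$. The following are equivalent.
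\begin{enumerate}
\item The sets $R(\Phi_1),\dots,R(\Phi_k)$ are pairwise disjoint.
\item No ergodic measures $\mu_1,\dots,\mu_k$ of $\Phi_1,\dots,\Phi_k$ resonate.
\end{enumerate}
\end{thm}

For products of $\times p_j$ invariant sets, Corso and Shmerkin \cite{CS} showed that a pairwise condition is enough. The hypothesis of Theorem \ref{BKPWthm} cannot replace (1), as we see by taking both systems to be $\{y/5,(y+2)/5,(y+6)/7\}$. Theorem \ref{SUM} has the following version for sets.

\begin{cor}\label{SETS}
Let $\Phi_1,\dots,\Phi_k$ satisfy condition (1) above, and let each of them satisfy the open set condition. Let $A_j\subset\R$ be non-empty compact sets with $A_j\subset\bigcup_{\varphi\in\Phi_j}\varphi(A_j)$. Then for all non-zero $a_1,\dots,a_k$,
\[
\Haus(a_1A_1+\dots+a_kA_k)=\min\{1,\Haus A_1+\dots+\Haus A_k\}.
\]
\end{cor}

Here are two concrete consequences.
\begin{itemize}
\item By Corollary \ref{SETS}: Furstenberg's sumset formula holds for all closed invariant sets of two piecewise affine expanding maps of $[0,1]$ with finitely many full branches, provided that no product of slopes of the first map equals a product of slopes of the second.
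\item By Theorem \ref{CONF}: if $\Phi$ is real analytic and $\Phi^+$ contains no affine map, then an ergodic measure of $\Phi$ resonates with no ergodic measure of any conformal system. Indeed the sets $\{\varphi'=r\}$ are finite, and an ergodic measure with an atom has dimension zero. This applies to all ergodic measures of the Gauss map with bounded partial quotients.
\end{itemize}
Shmerkin and Usuki \cite{SU} recently proved $L^q$ and slicing theorems for pairs of non-homogeneous self-similar systems with the open set condition. They assume a Diophantine lower bound on the distance between logarithms of products of ratios, and suggest that for slicing it may be enough for these products to be distinct. Theorem \ref{SUM} shows that this is enough for sums.

The same method applies to projections. Self-similar measures with dense rotations have no exceptional projections \cite{HS,FJ}. For ergodic measures, results of this kind were obtained in \cite{JR} for homogeneous planar systems. Below, a homothety is a map $y\mapsto ry+b$ with $r>0$, and an empty family of maps counts as having a common fixed point.

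\begin{thm}\label{PROJ}
Let $\Phi$ be a self-similar system on $\R^d$. Consider the statement
\begin{itemize}
\item[(P)] $\dim\pi\mu=\min\{1,\dim\mu\}$ for every ergodic measure $\mu$ of $\Phi$ and every orthogonal projection $\pi$ onto a line.
\end{itemize}
If $d=2$, then (P) holds if and only if the homotheties in $\Phi^+$ have a common fixed point. For any $d$, (P) holds if, for each subspace $V\neq\{0\},\R^d$, the maps in $\Phi^+$ whose linear parts preserve $V$ have a common fixed point.
\end{thm}

\subsection{Recurrence in place of equidistribution}
Zoom in on $\mu\times\nu$ along cylinders, and rescale each cylinder to its standard size. A fixed direction of projection then turns into a sequence of directions. The known proofs show that this sequence is well distributed and then apply Marstrand's theorem. For a non-homogeneous system the sequence depends on the digits of the point, and for a general ergodic measure we have no control of its distribution.

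We use the Poincar\'e recurrence theorem instead. The zooming process is stationary, but in general not ergodic. We show that each ergodic component has only countably many bad directions. If $\mu,\nu$ resonate, then in some component one single direction occurs with positive probability. It must then recur, and an exact return of the direction is an exact equality of derivatives.

The countability statement is modelled on a theorem of Wu \cite{Wu} for planar CP-distributions. We follow his strategy, which is to use Hochman's inverse theorem \cite{Ho} to show that the dimension jumps up near a bad direction. We need a version in $\R^d$ and for a different class of processes, so we include a full proof. The use of relative entropy in that proof is related to an argument in \cite[Section 3]{BKPW}.

\section{Structure of this paper}
Section \ref{NOT} fixes notation and states the results that we quote. In Section \ref{EXP} we introduce stationary expansions, and in Section \ref{BAD} we show that their bad directions lie in countably many proper subspaces. Section \ref{CLOCK} constructs a stationary expansion from a product of ergodic measures and proves Theorem \ref{CONF}. Theorems \ref{SUM}, \ref{PROJ} and Corollary \ref{SETS} are proved in Section \ref{SS}. Section \ref{FUR} contains a further application and an open problem.

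\section{Notation}\label{NOT}

\subsection{Dimensions}\label{DIM}
Logarithms are in base $2$. The lower local dimension of a probability measure $\zeta$ at $y$ is
\[
\underline{\dim}(\zeta,y)=\liminf_{r\to0}\frac{\log\zeta(B(y,r))}{\log r}.
\]
Its essential infimum is $\dim\zeta=\inf\{\Haus A:\zeta(A)>0\}$. If the limit exists and is almost everywhere constant, then $\zeta$ is exact dimensional. In that case dyadic cubes give the same limit almost everywhere. Convolving with a probability measure does not decrease $\dim$.

\subsection{Words}
For a word $w=i_0\dots i_{n-1}$ we put $\varphi_w=\varphi_{i_0}\circ\dots\circ\varphi_{i_{n-1}}$. Shift invariant measures are always extended to two-sided sequences $\omega\in\mathcal A^{\mathbb Z}$, and $\sigma$ is the left shift. We write $\omega|n=\omega_0\dots\omega_{n-1}$. The coding map is $\Pi\omega=\lim_n\varphi_{\omega|n}(y)$, which does not depend on $y$. By \cite[Theorem 2.8]{FH}, ergodic measures of self-similar and conformal systems are exact dimensional.

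\subsection{Entropy}
We use $H(\cdot\mid\cdot)$ and $I(\cdot\,;\cdot\mid\cdot)$ for conditional Shannon entropy and mutual information. For a bounded random vector $Y$, we write $[Y]_n=\lfloor2^nY\rfloor$, taken in each coordinate. If $Y$ has law $\lambda$, then $H_n(\lambda)=H([Y]_n)$. We often use the following fact without comment: if, given a $\sigma$-algebra $\G$, the vector $Y$ is confined to a ball of radius $C2^{-n}$, then $H([Y]_n\mid\G)=O_{C,d}(1)$. In particular, bi-Lipschitz maps and perturbations of size $O(2^{-n})$ change entropies at level $n$ by $O(1)$. By concavity,
\begin{equation}\label{TRIV}
H_n(\lambda*\tau)\geq H_n(\lambda)-O(1).
\end{equation}

\subsection{Hochman's inverse theorem}
Let $\lambda$ be a probability measure on $[0,1)$. Its \emph{random component of level $j$} is obtained by choosing a dyadic interval of length $2^{-j}$ according to $\lambda$, conditioning $\lambda$ on it, and rescaling it to $[0,1)$.

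\begin{thm}[{\cite[Theorem 2.7]{Ho}}]\label{INV}
For $\epsilon>0$ and $l\geq1$ there is $\delta>0$ such that the following holds for all large $m$. Let $\lambda,\tau$ be probability measures on $[0,1)$ with $H_m(\lambda*\tau)<H_m(\lambda)+\delta m$. Then there are disjoint $J_1,J_2\subset\{1,\dots,m\}$ with $\#J_1+\#J_2>(1-\epsilon)m$ such that:
\begin{itemize}
\item for $j\in J_1$, the random component of $\lambda$ of level $j$ has $H_l>(1-\epsilon)l$ with probability greater than $1-\epsilon$;
\item for $j\in J_2$, the random component of $\tau$ of level $j$ has $H_l<\epsilon l$ with probability greater than $1-\epsilon$.
\end{itemize}
\end{thm}

Given $\epsilon,l,m$, let $\sat(\lambda)$ be the probability that a random component of $\lambda$, with level chosen uniformly from $\{1,\dots,m\}$, has $H_l>(1-\epsilon)l$.

\begin{cor}\label{GROW}
For $\epsilon\in(0,1/2)$ and $l\geq1$ there is $\delta>0$ such that for all large $m$,
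\[
\sat(\lambda)<\epsilon\ \text{ and }\ H_m(\tau)\geq6\epsilon m\quad\Longrightarrow\quad H_m(\lambda*\tau)\geq H_m(\lambda)+\delta m.
\]
\end{cor}

\begin{proof}
Otherwise Theorem \ref{INV} applies. As $\sat(\lambda)<\epsilon$, we have $\#J_1\leq2\epsilon m$, so $\#J_2\geq(1-3\epsilon)m$. By the chain rule, $H_m(\tau)/m$ is within $O(l/m)$ of the mean of $H_l/l$ over the components of $\tau$ of levels $1,\dots,m$. This mean is at most $5\epsilon$, which is a contradiction for large $m$.
\end{proof}

\section{Stationary expansions}\label{EXP}

\subsection{The dimension function}
\begin{defn}
A stationary expansion in $\R^d$ consists of an invertible measure preserving map $T$ of a standard Borel probability space $(X,P)$, an increasing sequence of $\sigma$-algebras $\F_n=T^{-n}\F_0$, and a bounded measurable map $Z:X\to\R^d$ such that $\xi=Z-\frac12Z\circ T$ is $\F_1$-measurable. It is ergodic if $T$ is ergodic.
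\end{defn}

Put $Z_n=\sum_{i=0}^{n-1}2^{-i}\xi\circ T^i$. Then $Z_n$ is $\F_n$-measurable and
\begin{equation}\label{SPLIT}
Z=Z_n+2^{-n}Z\circ T^n,\qquad Z_{n+m}=Z_n+2^{-n}Z_m\circ T^n.
\end{equation}
In this section and the next we fix an ergodic stationary expansion, and a number $M\geq1$ which bounds $|Z|$ and all $|Z_n|$. For a subspace $V$ with orthogonal projection $\pi_V$, and for a vector $\theta$, we define
\[
h_n(V)=H([\pi_VZ]_n\mid\F_0),\qquad h_n(\theta)=H([\ip{\theta}{Z}]_n\mid\F_0).
\]

\begin{lma}\label{SUPER}
The limit $D(V)=\lim_n h_n(V)/n$ exists, and $D(V)\geq(h_n(V)-C)/n$ for all $n\geq1$, where $C=C(d,M)$. If $V'\to V$ and $n\to\infty$ along a sequence, then $\liminf h_n(V')/n\geq D(V)$.
\end{lma}

\begin{proof}
Write $Y=\pi_VZ$. By the chain rule, \eqref{SPLIT} and stationarity,
\[
h_{n+m}(V)\geq h_n(V)+H([Y]_{n+m}\mid\F_n)-H([Y]_n\mid\F_n)\geq h_n(V)+h_m(V)-C.
\]
So $h_n(V)-C$ is superadditive, and the first two claims follow. For fixed $m$, we have $h_m(V')\geq h_m(V)-O(1)$ once $\|\pi_{V'}-\pi_V\|\leq2^{-m}$. Hence $h_n(V')\geq\lfloor n/m\rfloor(h_m(V)-O(1))$. Take the lower limit and then let $m\to\infty$.
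\end{proof}

For $\theta\neq0$ we write $D(\theta)=D(\R\theta)=\lim_n h_n(\theta)/n$. Note that $h_n(\theta)=h_n(\R\theta)+O(1)$ uniformly for $1/2\leq|\theta|\leq2$.

\subsection{A pointwise bound}
The next lemma is a form of the local entropy averages of \cite{HS}. It is important that the measure $\zeta$ need not be related to $P$.

\begin{lma}\label{POINT}
Let $\zeta_x$ be a probability measure on $\R$, and let $F_x:\R^d\to\R$ be a $C^1$ function, both depending $\F_0$-measurably on $x$. Suppose that $\nabla F_x$ never vanishes and is uniformly bounded. Then for $P$-almost all $x$,
\[
\underline{\dim}\big(\zeta_x,F_x(Z(x))\big)\geq D\big(\nabla F_x(Z(x))\big).
\]
\end{lma}

\begin{proof}
We drop $x$ from the notation and enlarge $M$ so that $|\nabla F|\leq M$. The intervals $B_n=B(F(Z_n),2M^22^{-n})$ are $\F_n$-measurable and decreasing, and $B_n\supset B(F(Z),2^{-n})$.

Fix integers $m,N\geq1$ and a rational vector $\eta$ with $|\eta|\leq M+1$. Let $E\in\F_N$ be the event that $|\nabla F-\eta|\leq2^{-m}$ on $B(Z_N,M2^{-N})$. Let $W=[\ip{\eta}{Z_m}]_m$, and let $p$ be the conditional probability, given $\F_0$, of the observed value of $W$. Then $p$ is $\F_m$-measurable and $\E(-\log p)=h_m(\eta)+O(1)$.

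On $E$, for $n\geq N$, \eqref{SPLIT} and the mean value theorem give
\[
F(Z_{n+m})=F(Z_n)+2^{-n-m}(W\circ T^n+O(1)).
\]
Therefore there are $\F_n$-measurable intervals $J_w$, $w\in\mathbb Z$, which cover each point at most $C=C(M)$ times, such that $B_{n+m}\subset B_n\cap J_w$ on $E\cap\{W\circ T^n=w\}$. It follows that
\[
\E\Big(1_E\frac{\zeta(B_{n+m})}{p\circ T^n}\ \Big|\ \F_n\Big)\leq1_E\sum_w\zeta(B_n\cap J_w)\leq C1_E\,\zeta(B_n).
\]
By iteration, for each $a\geq N$ and $j\geq1$,
\[
\E\Big(1_E\,\zeta(B_{a+jm})\prod_{i=0}^{j-1}(p\circ T^{a+im})^{-1}\Big)\leq C^j.
\]
By Markov's inequality and the Borel--Cantelli lemma, almost surely on $E$ we have, for all large $j$,
\[
-\log\zeta(B_{a+jm})\geq\sum_{i=0}^{j-1}(-\log p)\circ T^{a+im}-j\log(2C).
\]
We average over $a=N,\dots,N+m-1$ and apply the ergodic theorem for $T$. As the $B_n$ decrease, we obtain
\[
\underline{\dim}(\zeta,F(Z))\geq\frac{h_m(\eta)-O(1)}m\geq\frac{h_m(\nabla F(Z))-O(1)}m
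\]
almost surely on $E$. Here $h_m(\nabla F(Z))$ is the deterministic function $h_m$ evaluated at the vector $\nabla F(Z)$. For each $m$, the countably many events $E$ cover $X$. Now let $m\to\infty$.
\end{proof}

\section{Bad directions}\label{BAD}

We call a vector $\theta\neq0$ \emph{bad} if $D(\theta)<\min\{1,D(\R^d)\}$. In this section we prove the following result.

\begin{thm}\label{COUNT}
The bad vectors of an ergodic stationary expansion lie in a countable union of proper subspaces of $\R^d$.
\end{thm}

For a unit vector $\theta$, we define
\[
N(\theta)=\big\{v\in\R^d:H\big([\ip vZ]_n\ \big|\ \F_0,[\ip\theta Z]_n\big)=o(n)\big\}.
\]
By subadditivity of entropy, $N(\theta)$ is a subspace which contains $\theta$, and $D(N(\theta))=D(\theta)$. In particular $N(\theta)$ is proper when $\theta$ is bad. The entropy in the definition is at most $h_n(N(\theta)+\R v)-h_n(\theta)+O_v(1)$. Therefore
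\begin{equation}\label{GAP}
D(N(\theta)+\R v)>D(\theta)\quad\text{for all }v\notin N(\theta).
\end{equation}

\begin{prop}\label{JUMP}
Let $\theta$ be a unit vector with $D(\theta)<1$. Along any sequence of unit vectors $\theta'\to\theta$ with $\theta'\notin N(\theta)$, we have $\liminf D(\theta')>D(\theta)$.
\end{prop}

\begin{proof}
Put $\alpha=D(\theta)$ and $V=N(\theta)$. Write $\theta'=\eta+\rho v'$, where $\eta\in V$, $\rho>0$ and $v'$ is a unit vector orthogonal to $V$. Define $n$ by $2^{-n-1}<\rho\leq2^{-n}$. Along the sequence, $\eta\to\theta$ and $n\to\infty$. After passing to a subsequence, we may assume that $D(\theta')$ tends to its lower limit and that $v'\to v$. By \eqref{GAP},
\[
\kappa=D(V+\R v)-\alpha\in(0,1].
\]
Let $\epsilon=\min\{\kappa/12,(1-\alpha)/2\}$. We will choose an integer $l$ and then an integer $m$. The $o(\cdot)$ notation refers to the limit along the sequence with $l,m$ fixed. The $O(1)$ terms do not depend on $l,m,n$.

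\medskip\noindent\emph{Step 1: two almost independent summands.}
Let $\G\subset\F_n$ be generated by $\F_0$ and $[\pi_VZ_n]_n$. Put
\[
U=2^n\ip\eta Z,\qquad S=2^n\rho\ip{v'}{Z_n},
\]
and write $U_t=[U]_t$, $S_t=[S]_t$. Then $S$ is $\F_n$-measurable, $H(U_0,S_0\mid\G)=O(1)$, and
\[
2^n\ip{\theta'}Z=U+S+O(2^{-n}).
\]
By the chain rule and Lemma \ref{SUPER},
\begin{equation}\label{GOAL}
h_{2n}(\theta')\geq h_n(\theta')+H([U+S]_n\mid\G)-O(1)\geq\alpha n+H([U+S]_n\mid\G)-o(n).
\end{equation}
Using \eqref{SPLIT}, Lemma \ref{SUPER} and $D(V)=\alpha$, we also have
\begin{align}
H(U_n\mid\G)&\leq h_{2n}(V)-h_n(V)+O(1)=\alpha n+o(n),\label{UUP}\\
H(U_n\mid\F_n)&=h_n(\eta)+O(1)\geq\alpha n-o(n),\label{ULOW}\\
H(S_n\mid\G)&=h_n(V+\R v')-h_n(V)+O(1)\geq\kappa n-o(n).\label{SLOW}
\end{align}
In particular,
\begin{equation}\label{MI}
I(U_n;S_n\mid\G)\leq H(U_n\mid\G)-H(U_n\mid\F_n)=o(n).
\end{equation}

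\medskip\noindent\emph{Step 2: reduction to convolutions.}
Let $q=\lfloor n/m\rfloor$. For $i\in\{0,m,\dots,(q-1)m\}$, let $\G_i$ be generated by $\G,U_i,S_i$. Let $\lambda_i,\tau_i$ be the conditional laws given $\G_i$ of $2^iU-U_i$ and $2^iS-S_i$. These are random measures on $[0,1)$. We write $\mathbf E,\mathbf P$ for expectation and probability when the index $i$ is also chosen uniformly at random.

Extra conditioning decreases entropy, so
\begin{align*}
\sum_iH(U_{i+m}\mid\G_i)&\geq H(U_{qm}\mid\F_n,U_0),\\
\sum_iH(S_{i+m}\mid\G_i)&\geq H(S_{qm}\mid\G,U_n,S_0).
\end{align*}
With \eqref{ULOW}, \eqref{SLOW} and \eqref{MI}, this gives
\begin{equation}\label{MEANS}
\mathbf EH_m(\lambda_i)\geq\alpha m-o(1),\qquad\mathbf EH_m(\tau_i)\geq\kappa m-o(1).
\end{equation}
The chain rule for mutual information gives
\[
\sum_iI(U_{i+m};S_{i+m}\mid\G_i)\leq\sum_iI(U_{i+m};S_n\mid\G,U_i)\leq I(U_n;S_n\mid\G)=o(q).
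\]
By Pinsker's inequality, the total variation distance between the law of $(U_{i+m},S_{i+m})$ given $\G_i$ and the product of its marginals tends to $0$ in $\mathbf P$-probability. Given $\G_i$, this pair lies in a known translate of $\{0,\dots,2^m-1\}^2$. On this fixed finite set, the entropy of the sum of the two coordinates is a bounded and uniformly continuous function of the law. Also
\[
H([U+S]_{i+m}\mid\G,[U+S]_i)\geq H(U_{i+m}+S_{i+m}\mid\G_i)-O(1).
\]
Summing over $i$, we conclude that
\begin{equation}\label{CONV}
H([U+S]_n\mid\G)\geq q\big(\mathbf EH_m(\lambda_i*\tau_i)-O(1)-o(1)\big).
\end{equation}

\medskip\noindent\emph{Step 3: $\lambda_i$ is rarely saturated.}
Let $\zeta_x$ be the conditional law of $\ip\theta Z$ given $\F_0$, and put
\[
f_l(x)=\zeta_x\big(B(\ip\theta{Z(x)},(2M+1)2^{-l})\big).
\]
By Lemma \ref{POINT} and bounded convergence, $\E(\alpha+l^{-1}\log f_l)_+\to0$ as $l\to\infty$.

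Let $1\leq j\leq m$ and $t=i+j$. Let $\mathcal H$ be generated by $\G,S_i,U_t$. The conditional law $\lambda_{i,j}$ of $2^tU-U_t$ given $\mathcal H$ is a random component of $\lambda_i$ of level $j$. Let $a$ and $b$ be the conditional probabilities of the observed value of $U_{t+l}$, given $\mathcal H$ and given $\F_{n+t}$ respectively. Then
\[
H_l(\lambda_{i,j})=\E(-\log a\mid\mathcal H).
\]
By \eqref{SPLIT}, $2^tU$ is the sum of an $\F_{n+t}$-measurable term and $\ip\eta{Z\circ T^{n+t}}$. This has two consequences. First, $b\leq f_l\circ T^{n+t}$ as soon as $|\eta-\theta|\leq2^{-l}$. Second, given $\F_{n+t}$, the variable $U_t$ has $O(1)$ possible values. Since $\F_{n+t}$ determines $\G$ and $S_i$, given $\F_{n+t}$ the number $a$ is a function of $U_{t+l}$. The sum of this function over the values compatible with a given value of $U_t$ is at most $1$. Hence $\E(a/b\mid\F_{n+t})=O(1)$, and so $\E(\log(a/b))_+=O(1)$. By Jensen's inequality,
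\begin{equation}\label{BELOW}
\E\big(\alpha-l^{-1}H_l(\lambda_{i,j})\big)_+\leq\E(\alpha+l^{-1}\log f_l)_++O(1/l)=:\epsilon_l.
\end{equation}
The number $\epsilon_l$ does not depend on $m,n,i,j$, and $\epsilon_l\to0$ as $l\to\infty$.

In the other direction, \eqref{UUP} gives
\[
\sum_{i,j}\E H_l(\lambda_{i,j})\leq\sum_{t=1}^{qm}H(U_{t+l}\mid\G,U_t)\leq lH(U_{n+l}\mid\G)\leq l(\alpha n+o(n)).
\]
Together with \eqref{BELOW}, this shows that the average over $i,j$ of $\E(l^{-1}H_l(\lambda_{i,j})-\alpha)_+$ is at most $\epsilon_l+o(1)$. As $1-\epsilon\geq\alpha+\epsilon$, two applications of Markov's inequality give
\[
\mathbf P(\sat(\lambda_i)\geq\epsilon)\leq\epsilon_l/\epsilon^2+o(1).
\]
We now fix $l$ so that $\epsilon_l/\epsilon^2\leq\kappa/4$.

\medskip\noindent\emph{Step 4: the gain.}
Let $\delta=\delta(\epsilon,l)$ be as in Corollary \ref{GROW}, and let $m$ be large. Since $H_m(\tau_i)\leq m$, \eqref{MEANS} shows that $H_m(\tau_i)\geq\kappa m/2\geq6\epsilon m$ with probability at least $\kappa/2-o(1)$. So Corollary \ref{GROW} applies to $(\lambda_i,\tau_i)$ with probability at least $\kappa/4-o(1)$. In the remaining cases we use \eqref{TRIV}. Thus
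\[
\mathbf EH_m(\lambda_i*\tau_i)\geq(\alpha+\kappa\delta/4)m-O(1)-o(1).
\]
We insert this into \eqref{CONV} and \eqref{GOAL}. By Lemma \ref{SUPER},
\[
D(\theta')\geq\frac{h_{2n}(\theta')-O(1)}{2n}\geq\alpha+\frac{\kappa\delta}8-O(1/m)-o(1).
\]
As $\delta$ does not depend on $m$, the result follows by taking $m$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{COUNT}]
Let $\theta$ be a bad unit vector. By Proposition \ref{JUMP}, there is an integer $K=K(\theta)$ such that $D(\theta')\geq D(\theta)+1/K$ for all unit vectors $\theta'\notin N(\theta)$ with $|\theta'-\theta|<1/K$. We split the bad unit vectors with a given value of $K$ into finitely many classes, so that each class has diameter less than $1/K$ and $D$ varies on it by less than $1/K$. If $\theta$ is any member of a class, then the whole class lies in the proper subspace $N(\theta)$.
\end{proof}

\section{Products of ergodic measures}\label{CLOCK}

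Let $\Phi_1,\dots,\Phi_k$ be self-similar or conformal systems, acting in dimensions $d_1,\dots,d_k$. Let $\mu_j=\Pi\bar\mu_j$ be ergodic measures of them. We write
\[
d=\sum_jd_j,\quad\bar\mu=\prod_j\bar\mu_j,\quad\mu=\prod_j\mu_j,\quad s=\sum_j\dim\mu_j.
\]
For $\omega=(\omega^1,\dots,\omega^k)$ we put $\Pi\omega=(\Pi\omega^1,\dots,\Pi\omega^k)$. For $\theta\in\R^d$, let $\theta\mu$ be the image of $\mu$ under $\ip\theta\cdot$.

\subsection{Limit geometries}
Consider one of the systems, and drop the index $j$. We claim that there are uniformly bi-Lipschitz $C^1$ maps $G_\omega$ such that
\begin{equation}\label{CHART}
G_\omega\circ\varphi_{\omega_0}=L(\omega)G_{\sigma\omega}+b(\omega),\qquad L(\omega)=r(\omega)O(\omega).
\end{equation}
Here $b$ is bounded, $O(\omega)$ is orthogonal, and $r$ takes values in a compact subset of $(0,1)$. Moreover $G_\omega,L(\omega),b(\omega)$ are measurable functions of $(\omega_i)_{i\leq0}$.

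For a self-similar system we take $G_\omega$ to be the identity. For a conformal system on an interval $J$ we use Sullivan's limit geometries \cite{Su,BF}. Let $f_n=\varphi_{\omega_{-n}}\circ\dots\circ\varphi_{\omega_{-1}}$, and compose $f_n$ with an affine map to obtain an increasing bijection $J\to[0,1]$. By the chain rule and the H\"older condition, $\log|f_n'(y)|-\log|f_n'(y')|$ is a partial sum of a series whose terms decay at a uniform geometric rate. So the normalized maps converge in $C^1$ to a map $G_\omega$, whose derivative is uniformly bounded away from $0$ and $\infty$. By construction, $G_{\sigma\omega}$ is the normalization of $G_\omega\circ\varphi_{\omega_0}$. This is \eqref{CHART}, with $r(\omega)$ equal to the length of $G_\omega(\varphi_{\omega_0}J)$.

\subsection{The zooming process}
We continue with a single system. Put
\[
L_n(\omega)=L(\omega)\cdots L(\sigma^{n-1}\omega)=r_n(\omega)O_n(\omega).
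\]
Consider the space of triples $(\omega,u,g)$, where $0\leq u<-\log r(\omega)$ and $g$ is an orthogonal matrix. We give it the normalized restriction of the product of the symbolic measure, Lebesgue measure and Haar measure. Define
\[
T(\omega,u,g)=\big(\sigma^n\omega,\ u+1+\log r_n(\omega),\ gO_n(\omega)\big),
\]
where $n\geq0$ is the unique integer for which the right side is in the space. This is the time one map of a suspension flow, so it is invertible and measure preserving. Let $\F_0$ be generated by $u$, $g$ and $(\omega_i)_{i\leq0}$, and put
\[
A=2^ug,\qquad Z=A\,G_\omega(\Pi\omega).
\]
Then $A\circ T=2AL_n(\omega)$, and by \eqref{CHART},
\[
Z-\tfrac12Z\circ T=A\sum_{i=0}^{n-1}L_i(\omega)b(\sigma^i\omega).
\]
By running the flow backwards, we see that $T^{-1}\F_0$ determines $n,u,g$ and $(\omega_i)_{i\leq n}$. So we have a stationary expansion.

From now on $(X,P,T,\F_0,Z)$ is the direct product of these expansions over $j=1,\dots,k$. Thus $A$ is a block diagonal matrix and $G_\omega$ is a product map. The law of $\omega$ under $P$ is equivalent to $\bar\mu$, with bounded density. Each ergodic component $P'$ of $P$ gives an ergodic stationary expansion, with its own dimension function $D_{P'}$.

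\begin{lma}\label{FULL}
For almost every ergodic component $P'$, we have $D_{P'}(\R^d)=s$.
\end{lma}

\begin{proof}
We first work with $\bar\mu$. Let $\mathcal P$ be generated by the letters $\omega^j_i$ with $i\leq0$, and let $\mu_\omega$ be the conditional law of $\Pi\omega$ given $\mathcal P$. Define $e_n(\omega)$ so that the dyadic cube of side $2^{-n}$ containing $\Pi\omega$ has $\mu$-measure $2^{-ne_n(\omega)}$. By exact dimensionality, $e_n\to s$ almost surely. The convergence also holds in $L^1$, because $\bar\mu(e_n>d+t)=O(2^{-nt})$ for $t>0$.

By Gibbs' inequality, $H_n(\mu_\omega)\leq n\E(e_n\mid\mathcal P)$. The expectation of the difference is $I([\Pi\omega]_n;\mathcal P)$. For a suitable integer $c$, the letters with indices $0,\dots,cn$ determine $\Pi\omega$ up to $O(2^{-n})$. Hence, writing $h(\bar\mu_j)$ for the entropy of the shift,
\[
I([\Pi\omega]_n;\mathcal P)\leq\sum_j\big(H(\omega^j_0,\dots,\omega^j_{cn})-cn\,h(\bar\mu_j)\big)+O(1)=o(n).
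\]
It follows that $H_n(\mu_\omega)/n\to s$ in $L^1(\bar\mu)$.

The constraints which define $X$ are $\F_0$-measurable. So under $P$, the conditional law of $\Pi\omega$ given $\F_0$ is still $\mu_\omega$. The conditional law $\nu_x$ of $Z$ is a uniformly bi-Lipschitz image of it. Therefore $H_n(\nu_x)/n\to s$ in $L^1(P)$.

Next, the $\F_n$ generate the Borel $\sigma$-algebra. If $E$ is an invariant set, then $\|1_E-\E(1_E\mid\F_n)\|_1$ does not depend on $n$ and tends to $0$. So all invariant sets belong to $\F_0$ modulo null sets. Consequently $\nu_x$ is also the conditional law of $Z$ given $\F_0$ under almost every $P'$. Thus
\[
D_{P'}(\R^d)=\lim_n\frac1n\int H_n(\nu_x)\,dP'(x),
\]
and the $L^1$ convergence shows that this limit equals $s$ for almost every $P'$.
\end{proof}

\subsection{The moving direction}
For $x\in X$, let $Q(x)$ be the derivative of $y\mapsto AG_\omega(y)$ at $\Pi\omega$. Let $n_j=n_j(x,n)$ be the number of times $T^n$ shifts the sequence $\omega^j$. Note that $n_j\to\infty$ as $n\to\infty$. By differentiating \eqref{CHART} we obtain
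\begin{equation}\label{COC}
Q(T^nx)=2^nQ(x)\Lambda_n(x),
\end{equation}
where $\Lambda_n(x)$ is block diagonal, and its $j$-th block is the derivative of $\varphi_{\omega^j|n_j}$ at $\Pi\sigma^{n_j}\omega^j$. Given $\theta\neq0$, we put
\[
\Theta(x)=Q(x)^{-\top}\theta.
\]

\begin{prop}\label{KEY}
Suppose that $\dim\theta\mu<\min\{1,s\}$, and let $\mathcal N\subset X$ be a $P$-null set. Then there are an ergodic component $P'$ with $P'(\mathcal N)=0$ and a proper subspace $W\subset\R^d$ such that $P'(\Theta\in W)>0$.
\end{prop}

\begin{proof}
The set
\[
E=\big\{x:\underline{\dim}(\theta\mu,\ip\theta{\Pi\omega})<\min\{1,s\}\big\}
\]
has positive $P$-measure. By Lemma \ref{FULL}, we can choose a component with $P'(E)>0$, $P'(\mathcal N)=0$ and $D_{P'}(\R^d)=s$. We apply Lemma \ref{POINT} to $P'$, with
\[
\zeta_x=\theta\mu,\qquad F_x(z)=\ip\theta{G_\omega^{-1}(A^{-1}z)}.
\]
In a conformal coordinate, $G_\omega^{-1}$ is extended to a $C^1$ map of $\R$ which is affine on each side of $[0,1]$. We have $F_x(Z)=\ip\theta{\Pi\omega}$ and $\nabla F_x(Z)=\Theta(x)$. Hence for $P'$-almost all $x\in E$, the vector $\Theta(x)$ is bad for $D_{P'}$. By Theorem \ref{COUNT}, the bad vectors lie in countably many proper subspaces. One of them contains $\Theta$ with positive probability.
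\end{proof}

\begin{proof}[Proof of Theorem \ref{CONF}]
Take $k=d=2$, and let $\theta=(a_1,a_2)$ witness the resonance. Suppose that the conclusion fails. By Fubini's theorem, for all $\varphi\in\Phi^+$ and $\psi\in\Psi^+$ the set $\{(y_1,y_2):\varphi'(y_1)=\psi'(y_2)\}$ is $\mu\times\nu$-null. Let $\mathcal N$ be the set of $x$ such that
\[
\varphi'(\Pi\sigma^{n_1}\omega^1)=\psi'(\Pi\sigma^{n_2}\omega^2)
\]
for some $\varphi\in\Phi^+$, $\psi\in\Psi^+$ and $n_1,n_2\geq0$. By shift invariance, $P(\mathcal N)=0$.

Let $P'$ and $W$ be given by Proposition \ref{KEY}. Then $W$ is a line. By Poincar\'e recurrence, there is $x\notin\mathcal N$ such that $\Theta(T^nx)$ is parallel to $\Theta(x)$ for infinitely many $n$. The matrices in \eqref{COC} are diagonal, so $\Theta(T^nx)=2^{-n}\Lambda_n(x)^{-1}\Theta(x)$. Both coordinates of $\Theta(x)$ are non-zero. Hence the two diagonal entries of $\Lambda_n(x)$ agree for these $n$. When $n$ is large we have $n_1,n_2\geq1$, so $x\in\mathcal N$. This is a contradiction.
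\end{proof}

\section{Self-similar systems, invariant subspaces}\label{SS}

In this section all systems are self-similar, and $L_w$ is the linear part of $\varphi_w$. We keep the notation of Section \ref{CLOCK}. The matrices $\Lambda_n(x)$ now range over a countable set. This allows us to turn the subspace in Proposition \ref{KEY} into an invariant one.

\begin{thm}\label{STRUCT}
Suppose that $\theta\neq0$ and $\dim\theta\mu<\min\{1,s\}$. Then there is a proper subspace $V\ni\theta$ such that the following holds for a set of $\omega$ of positive $\bar\mu$-measure. There are tuples $(n_1,\dots,n_k)$, with $\min_jn_j$ arbitrarily large, for which
\[
\Lambda=\operatorname{diag}(L_{\omega^1|n_1},\dots,L_{\omega^k|n_k})
\]
satisfies $\Lambda^\top V=V$.
\end{thm}

\begin{proof}
Consider the vectors $\operatorname{diag}(L_{w_1},\dots,L_{w_k})^{-\top}\theta$, where the $w_j$ are possibly empty words. Let $\mathcal V$ be the countable family of proper subspaces which contain $\theta$ and are spanned by such vectors. Let $\mathcal N$ be the set of $x\in X$ for which $\omega$ has the stated property for some $V\in\mathcal V$. It is enough to show that $P(\mathcal N)>0$.

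Suppose not. Take $P'$ and $W$ from Proposition \ref{KEY}, and let $E=\{\Theta\in W\}$. Put
\[
W(x)=\spn\{\Theta(T^nx):n\geq0,\ T^nx\in E\}\subset W.
\]
We have $W(Tx)\subset W(x)$, and the dimensions of these spaces have the same distribution. So they are almost surely equal. By ergodicity, $W(x)$ is $P'$-almost surely a fixed proper subspace $W_0$. Define $V(x)=Q(x)^\top W_0$. By \eqref{COC},
\[
Q(x)^\top\Theta(T^nx)=2^{-n}\Lambda_n(x)^{-\top}\theta,\qquad V(T^nx)=\Lambda_n(x)^\top V(x).
\]
The first identity shows that $V(x)\in\mathcal V$ for almost all $x\in E$. So there is $V\in\mathcal V$ with $P'(V(x)=V)>0$. By Poincar\'e recurrence and the second identity, almost every $x$ with $V(x)=V$ satisfies $\Lambda_n(x)^\top V=V$ for infinitely many $n$. This contradicts $P'(\mathcal N)=0$.
\end{proof}

The following construction supplies the examples for the converse statements.

\begin{lma}\label{EX}
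Suppose that $\varphi_w,\varphi_{\tilde w}\in\Phi^+$ have scalar linear parts $r,\tilde r$ and different fixed points. Let $N\geq0$ be such that $\rho=r^{N+1}\tilde r\in(0,1/4)$. Then $\Phi$ has an ergodic measure $\mu$ of dimension $1/\log(1/\rho)$ with the following property. There are vectors $c$ and $e\neq0$ such that the law of $c+e\sum_{n\geq0}\varepsilon_n\rho^n$, where the $\varepsilon_n$ are independent and uniform in $\{0,1\}$, is absolutely continuous with respect to $\mu$.
\end{lma}

\begin{proof}
Contractions with different fixed points do not commute. So the words $w\tilde ww^N$ and $\tilde www^N$ give distinct maps with linear part $\rho$. The two words have the same length $\ell$. Let $\beta$ be the law of a sequence formed by concatenating independent uniform choices of them, with a word starting at index $0$. Then $\beta$ is invariant and ergodic for $\sigma^\ell$, so $\ell^{-1}\sum_{i<\ell}\sigma^i\beta$ is invariant and ergodic for $\sigma$. Let $\mu$ be its image under $\Pi$. The measure $\Pi\beta\leq\ell\mu$ has the stated form, and it has exact dimension $1/\log(1/\rho)$. Since $\mu$ is exact dimensional, it has the same dimension.
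\end{proof}

\begin{proof}[Proof of Theorem \ref{SUM}]
Suppose that $\mu_1,\dots,\mu_k$ resonate. If we discard the measures of dimension zero, the remaining ones still resonate. So we may assume that all dimensions are positive. We apply Theorem \ref{STRUCT} with $\theta=(a_1,\dots,a_k)$. Each matrix $\Lambda$ it provides is diagonal, and the vectors $\theta,\Lambda\theta,\dots,\Lambda^{k-1}\theta$ lie in the proper subspace $V$. As all $a_j$ are non-zero, the Vandermonde determinant shows that two diagonal entries of $\Lambda$ agree. Hence there are $i\neq j$ such that, for a set of $\omega$ of positive measure,
\begin{equation}\label{EQUAL}
L_{\omega^i|n}=L_{\omega^j|n'}\quad\text{along a sequence with }n,n'\to\infty.
\end{equation}
The measure $\mu_i$ is not a point mass. So there are two letters, each occurring in $\omega^i_0\omega^i_1\dots$ almost surely, whose maps have different fixed points. For large $n$ the word $\omega^i|n$ contains both. By moving these two letters to the front of the word, in either order, we get two distinct maps in $\Phi_i^+$ with derivative $L_{\omega^i|n}$. The same holds for $j$. By \eqref{EQUAL}, $R(\Phi_i)\cap R(\Phi_j)\neq\emptyset$. Thus (1) implies (2).

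Conversely, suppose that $r\in R(\Phi_1)\cap R(\Phi_2)$. Distinct affine contractions with the same derivative have different fixed points. We apply Lemma \ref{EX} to both systems, with the same large even $N$. This gives $\mu_1,\mu_2$ of dimension $t=1/\log(1/\rho)<1/2$, where $\rho=r^{N+2}$, and numbers $e_1,e_2\neq0$. Let $a_1=1/e_1$ and $a_2=1/e_2$. For $j>2$, let $a_j=1$ and let $\mu_j$ be the point mass at the fixed point of a map in $\Phi_j$. Then the convolution gives positive mass to a translate of
\[
\Big\{\sum_{n\geq0}\delta_n\rho^n:\delta_n\in\{0,1,2\}\Big\}.
\]
This set has dimension at most $t\log3<2t<1$. So the measures resonate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{SETS}]
Fix $j$. The one-sided sequences $\omega$ with $\Pi\sigma^n\omega\in A_j$ for all $n\geq0$ form a subshift $K$, and the hypothesis on $A_j$ gives $\Pi K=A_j$. Let $s_j$ be the number for which the potential $s_j\log|L_{\omega_0}|$ has zero topological pressure on $K$. Covering by cylinders shows that $A_j$ has upper box dimension at most $s_j$. As the shift is expansive, the potential has an ergodic equilibrium state. Its entropy divided by its Lyapunov exponent is $s_j$. Under the open set condition, this ratio is the dimension of its image $\mu_j$, which is carried by $A_j$. So the Hausdorff and box dimensions of $A_j$ both equal $s_j=\dim\mu_j$.

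The lower bound now follows from Theorem \ref{SUM}. The upper bound holds because the sum is a Lipschitz image of $A_1\times\dots\times A_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{PROJ}]
Suppose that (P) fails for $\mu$. Then $\dim\mu>0$, so $\mu$ has no atoms. We apply Theorem \ref{STRUCT} with $k=1$. For the linear part $L$ of a similarity, $L^\top V=V$ is equivalent to $LV=V$. So there is a subspace $V\neq\{0\},\R^d$ such that, for a set of $\omega$ of positive measure, $L_{\omega|n}V=V$ at infinitely many times $n$.

If the maps in $\Phi^+$ whose linear parts preserve $V$ all fix a point $z$, then $\Pi\omega=z$ for all these $\omega$. This is impossible, and the last claim of the theorem follows.

Now let $d=2$. Only four orthogonal matrices preserve the line $V$. So for each of these $\omega$, the orthogonal part of $L_{\omega|n}$ takes the same value at infinitely many times $n_1<n_2<\dots$. The words between consecutive such times give homotheties. If all homotheties in $\Phi^+$ fix $z$, then $\Pi\omega=\varphi_{\omega|n_1}(z)$. Thus $\mu$ gives positive mass to a countable set, which is again impossible.

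Conversely, suppose that $\Phi^+$ contains two homotheties with different fixed points. Lemma \ref{EX} gives an ergodic measure of positive dimension which gives positive mass to a line. Its projection onto a perpendicular line has an atom. So (P) fails.
\end{proof}

\section{Further remarks and problems}\label{FUR}

\subsection{Digit frequencies}
Even when condition (1) of Theorem \ref{SUM} fails, \eqref{EQUAL} restricts which measures can resonate. Consider a self-similar system on $\R$ with contraction ratios $r_i\in(0,1)$, and an ergodic symbolic measure $\bar\mu$ with letter frequencies $p_i$. For a $\mathbb Q$-linear map $f:\R\to\R$, we put
\[
\chi_{\bar\mu}(f)=\frac{\sum_ip_if(\log r_i)}{\sum_ip_i\log r_i}.
\]

\begin{cor}
Let $\mu_j=\Pi\bar\mu_j$, $1\leq j\leq k$, be ergodic measures of self-similar systems on $\R$. If the functions $\chi_{\bar\mu_1},\dots,\chi_{\bar\mu_k}$ are pairwise distinct, then $\mu_1,\dots,\mu_k$ do not resonate.
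\end{cor}

\begin{proof}
If $\omega^j$ has the typical letter frequencies, then for every $f$,
\[
\frac{f(\log|L_{\omega^j|n}|)}{\log|L_{\omega^j|n}|}\to\chi_{\bar\mu_j}(f).
\]
So \eqref{EQUAL} implies that $\chi_{\bar\mu_i}=\chi_{\bar\mu_j}$.
\end{proof}

For example, two ergodic measures of the single system $\{y/2,(y+2)/3\}$ can resonate only if they have the same digit frequencies. To see this, take $f$ with $f(\log2)=1$ and $f(\log3)=0$.

\subsection{Intersections}
We have not proved the slicing statement suggested in \cite{SU}, and our argument does not seem to give it. Theorem \ref{COUNT} concerns the bad directions of one fixed process. For sums, the codings of the summands are independent and their law is given in advance. A large slice couples the two codings, and the coupling may depend on the slope. It would be interesting to know whether a countability statement can hold uniformly over all such couplings.

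\end{document}
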